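\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\oK}{\overline K}
\newcommand{\oL}{\overline L}
\newcommand{\tX}{\widetilde X}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\isom}{\stackrel{\sim}{\to}}

\begin{document}

\title[The Grothendieck conjecture over $\F_q((t))$]{On the Grothendieck conjecture for hyperbolic curves over local fields of positive characteristic}
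\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the absolute form of Grothendieck's anabelian conjecture for non-isotrivial hyperbolic curves over local fields of positive characteristic. Every isomorphism between the tame fundamental groups of such curves is induced by an isomorphism between their perfections, which is unique up to Frobenius. On the way we establish resolution of nonsingularities in equal characteristic. As an application, we solve the profinite cuspidalization problem over these fields.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

This paper answers the following question.

\begin{problem}
Let $X$ be a hyperbolic curve over $K=\F_q((t))$. Does the tame fundamental group $\Pi_X$, as an abstract profinite group, determine $K$ and $X$? In particular, does it determine the fundamental groups of the curves obtained by removing points from $X$?
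\end{problem}

Two reservations are necessary. First, fundamental groups do not detect Frobenius morphisms, so one can only hope to recover the perfection $X^{\pf}$. Second, if $X$ comes from a curve $X_0$ over $\F_q$, then $\Pi_X=\Pi_{X_0}\times_{G_{\F_q}}G_K$, and this group inherits automorphisms of $G_K$ that do not come from the field $K$. We therefore assume that $X$ is \emph{non-isotrivial}, i.e., that $X_{\oK}$ cannot be defined over $\overline{\F}_p$. No other hypothesis is needed.

\begin{intthm}
Let $X$, $Y$ be hyperbolic curves over local fields $K$, $L$ of characteristic $p>0$, and suppose that $X$ is non-isotrivial. Then the natural map
\[
\mathrm{Isom}(X^{\pf},Y^{\pf})/\mathrm{Fr}^{\Z}\longrightarrow \mathrm{Isom}(\Pi_X,\Pi_Y)/\mathrm{Inn}(\Pi_Y)
\]
is bijective. Here the left-hand side refers to isomorphisms of schemes, and $\mathrm{Fr}$ is the absolute Frobenius.
\end{intthm}

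The curves may be proper or affine, $p=2$ is allowed, and no compatibility with the base fields is assumed. The main geometric ingredient is the following \emph{resolution of nonsingularities}.

\begin{intthm}
Let $X$ be a proper non-isotrivial hyperbolic curve over a local field $K$ of characteristic $p$. Then every type $2$ point of the Berkovich space of $X_{\oK}$ is the image of a point which corresponds to an irreducible component of the stable reduction of a connected finite \'etale covering of $X_{\oK}$.
\end{intthm}

Theorem A also settles the cuspidalization problem over these fields.

\begin{intthm}
In the situation of Theorem A, let $\alpha:\Pi_X\isom\Pi_Y$ be an isomorphism, induced by $f:X^{\pf}\isom Y^{\pf}$. For every finite set $S$ of closed points of $X$, $\alpha$ lifts to an isomorphism $\pi_1(X\setminus S)\isom\pi_1(Y\setminus f(S))$ of full \'etale fundamental groups which preserves cuspidal decomposition groups. It also lifts to outer isomorphisms $\pi_1(X_r)\isom\pi_1(Y_r)$ for the configuration spaces of all dimensions $r$, compatible with the projections and the symmetric groups.
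\end{intthm}

The paper is organized as follows. In Section 1 we attach an almost exact differential form to an Artin--Schreier covering, and show that its zeros produce components of the stable reduction.

Section 2 contains the main construction. We use a cyclic covering of degree prime to $p$ which is ramified along a long theta-shaped subgraph of the dual graph. Modulo the maximal ideal, the Cartier operator has a kernel at one end of this subgraph and a cokernel at the other. This forces the existence of Artin--Schreier coverings of very large conductor. Their forms converge, after rescaling, to a form which is multiplied by a constant $\mu$, $|\mu|<1$, along a loop of the dual graph.

In Section 3 we deduce that the limit forms make up vector spaces over a local field $\F((\mu))$. Their dimension is unbounded, while their field of definition is fixed. This proves Theorem B.

In Section 4 we show that an isomorphism of fundamental groups matches points, together with the $\F((\mu))$-linear conditions which they impose on these spaces. In Section 5 a lemma on secant spaces shows that this matching is algebraic, and Theorems A and C follow.

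We close with a remark on earlier work. The conjecture is known over finite fields (\cite{Ta1}, \cite{Mo2}) and for non-isotrivial curves over finitely generated fields of characteristic $p$ (\cite{St}). Over $p$-adic fields it is known in the relative form (\cite{Mo1}) and in the absolute form (\cite{MT}; cf.\ also \cite{Le2}). To our knowledge, even the relative form was open over $\F_q((t))$. Cuspidalization was developed over finite fields in \cite{Mo2} and \cite{Wa}, by means of Frobenius weights.

Resolution of nonsingularities in mixed characteristic originates in \cite{Ta4}. In the form of Theorem B, it is due to Lepage \cite{Le1} for Mumford curves and to Mochizuki--Tsujimura \cite{MT} in general. We borrow three ideas from \cite{Le1}: that zeros of forms attached to wild torsors give components, that a dimension count prescribes these zeros, and that polynomial relations satisfied by a period can be transported. The torsors used there are $\Z_p(1)$-torsors, which supply $\Q_p$-vector spaces of forms. In characteristic $p$ the integers act on forms through $\F_p$, and Section 2 provides the substitute. Our local input is the theta divisor of Raynaud and Tamagawa.

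\section*{Notations and Conventions}

\noindent{\bf Fields:}
A \emph{local field} is a finite extension of $\F_p((t))$. We fix a prime $l\ne p$. We write $\oK$ for an algebraic closure of $K$, and analytic spaces are taken over its completion.

\medskip
\noindent{\bf Fundamental Groups:}
We write $\Pi_X$ for the tame fundamental group of $X$, and $\Delta_X$ for its geometric part. A \emph{covering} of a proper curve $X$ is a connected finite \'etale covering of $X_{\oK}$.

\medskip
\noindent{\bf Curves:}
Let $X$ be a proper hyperbolic curve. We identify the dual graph $\cG=\cG(X)$ of its geometric stable reduction with the skeleton of its Berkovich space. Thus a \emph{vertex} $v$ is a type $2$ point. It corresponds to a normalized component $Z_v$ of genus $g_v$, and $Z_v^\circ$ is the complement of the nodes in $Z_v$. An edge $e$ corresponds to an open annulus of length $\ell(e)$. We use the following standard facts (cf.\ \cite{BPR}, \cite{LL}).
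\begin{itemize}
\item The complement of the vertices consists of these annuli and of open discs. No open disc or open annulus contains a vertex.
\item In a covering, every point above a vertex is a vertex.
\item A Galois covering of degree prime to $p$ extends to an admissible covering of stable models. It is split over open discs and is a Kummer covering over annuli.
\end{itemize}
A \emph{disc in $X$} means a closed disc, of radius in $|\oK^\times|$, disjoint from the skeleton. We call $X$ \emph{good} if $\cG$ has no self-loops, its first Betti number is at least $2$, and every $g_v\ge2$.

\section{Exact forms and Artin--Schreier coverings}

This section collects the local tools. We begin by reducing to good curves.

\begin{lemma}\label{good}
Let $X$ be proper and non-isotrivial. The good coverings whose groups are normal in $\Pi_X$ are cofinal. Given an edge of such a covering, there is a further such covering whose graph has a cycle lying above this edge.
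\end{lemma}

\begin{proof}
If $X$ has good reduction, the specialization map on $\Delta_X$ is not an isomorphism (\cite{Ta3}, Theorem 0.3). If a Galois covering has good reduction, its group acts faithfully on the special fibre, so by purity it extends to an \'etale covering of the smooth model. Hence some covering has singular stable reduction, and so do all coverings of it.

A further characteristic covering of degree prime to $p$ has all $g_v\ge2$ (\cite{Mo3}, Remark 1.1.5). Now lift the maximal abelian \'etale covering of exponent $l$ of its special fibre, of degree $d$, say. The new graph has no self-loops. Each edge has $d$ preimages and each vertex has at most $d/16$, so there are two independent cycles above each edge.
\end{proof}

Let $X$ be good, of genus $g$. Put $n=p^m+1$ with $m\ge3$, so that $p$ has order $2m$ modulo $n$. Let $\lambda:\Delta_X\twoheadrightarrow\mu_n$ be a character, with covering $\tX$. A \emph{$\lambda^j$-form} is a differential form on $\tX$ on which $\Delta_X$ acts through $\lambda^j$, and similarly for functions. The $\lambda^{p^i}$-forms make up a space of dimension $g-1$. The dualizing sheaf of the stable model defines absolute values $|\omega|(v)$ at the vertices of $X$. If $|\omega|(v)\ne0$, it also defines a reduction $\bar\omega_v$, up to a scalar.

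Let $e$ be an oriented edge from $v$ to $v'$. Write its annulus as $\exp(-\ell(e))<|T|<1$, with $|T|=1$ at $v$. On it a $\lambda$-form has an expansion
\[
\omega=\sum_{k\in a(e)+\Z}b_kT^k\,\frac{dT}{T},\qquad |b_k|\le|\omega|(v),\quad |b_k|\exp(-k\ell(e))\le|\omega|(v').
\]
Here $a(e)\in\frac1n\Z/\Z$ is the \emph{exponent} of $\lambda$, and $a(\bar e)=-a(e)$ for the opposite edge. We say that $T^kdT/T$ has \emph{order} $k$. The character $\lambda$ induces characters $\lambda_v$ of the groups $\pi_1(Z_v^\circ)$. Conversely, any family of such local characters with opposite exponents along each edge can be glued, and the gluing data may be chosen freely.

The Cartier operator $C$ is $p^{-1}$-linear and maps $\lambda^p$-forms to $\lambda$-forms. It satisfies $|C\omega|^p\le|\omega|$ and commutes with reduction. We call $\omega$ \emph{exact} if $C\omega=0$.

\begin{defi}
A \emph{weight} is a function $\psi$ on the vertices, with values in $\log|\oK^\times|$. Its \emph{slope} along $e$ is $s(e)=(\psi(v')-\psi(v))/\ell(e)$. We put
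\[
\|\omega\|_\psi=\max_v|\omega|(v)\exp\psi(v),\qquad \|\omega\|=\|\omega\|_0 .
\]
We write $B_v(\lambda,\psi)$ for the space of exact meromorphic $\lambda_v$-forms on $Z_v$ which are holomorphic on $Z_v^\circ$ and have order $\ge s(e)$ at each node $e$.
\end{defi}

\begin{lemma}[Maximum principle]\label{max}
Suppose that $|\omega|\exp\psi$ attains its maximum at $v$, and that $|C\omega|(v)^p<|\omega|(v)$. Then $0\ne\bar\omega_v\in B_v(\lambda,\psi)$. The second hypothesis follows from the first if $\|C\omega\|_{\psi/p}^p<\|\omega\|_\psi$.
\end{lemma}

\begin{proof}
The reduction is killed by $C$. If $|b_k|=|\omega|(v)$, then $|\omega|(v')\ge|\omega|(v)\exp(-k\ell(e))$, and maximality gives $k\ge s(e)$. The last assertion is clear.
\end{proof}

Next we study the local spaces. Let $\nu:\pi_1(Z_v^\circ)\to\mu_n$ be ramified at the set $S$ of nodes. Let $k=(k_e)_{e\in S}$ be a family of representatives of its exponents. Let $B(\nu,k)$ be the space of exact $\nu$-forms of order $\ge k_e$ at each $e\in S$ and holomorphic elsewhere. Let $k'_e$ be the least element of $\frac1n\Z$ with $pk'_e\in k_e+\Z_{\ge0}$. Put $|k|=\sum k_e$ and $|k'|=\sum k'_e$.

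The $\nu^{1/p}$-functions of orders $\ge k'_e$ form a line bundle $\cN$ of degree $-|k'|$. With $D=\sum(pk'_e-k_e)e$, differentiation gives
\[
B(\nu,k)=H^0(\mathcal B),\qquad \mathcal B=\mathrm{Coker}\bigl(\cN\to F_*(\cN^p(D))\bigr),\qquad \chi(\mathcal B)=|k'|-|k| .
\]
The pairing $(df,dh)\mapsto C(f\,dh)$ identifies the Serre dual of $\mathcal B$ with the bundle attached to $(\nu^{-1},1-k)$. Indeed, locally it pairs $T^i$ with $T^{p-i}$.

\begin{defi}
The character $\nu\ne1$ is \emph{general} if one of the following holds.
\begin{itemize}
\item $S=\emptyset$, and $B(\nu^{p^i},\emptyset)=0$ for all $i$.
\item $\#S\in\{2,3\}$, and $B(\nu^{p^i},k)=0$ for all $i$ and all $k$ such that $-1<k_e<2$ and $|k|=|k'|\in\{1,\#S-1\}$.
\end{itemize}
\end{defi}

\begin{lemma}\label{general}
Let $m$ be large, depending only on $X$. For every $v$, every set $S$ of $0$, $2$ or $3$ nodes of $Z_v$, and every family of nonzero exponents on $S$ with sum zero, there is a general character with these exponents.
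\end{lemma}

\begin{proof}
By duality, and since $\nu^{-1}=\nu^{p^m}$, it suffices to treat $S=\emptyset$ and $|k|=|k'|=1$. Then either $D=0$ and $\deg\cN=0$, or $\deg D=p-1$ and $\deg\cN=-1$. In both cases $\mathcal B$ has no cohomology for $\cN$ outside a divisor $\Theta_D$ of the relevant component of the Picard scheme. This is \cite{Ra}, Th\'eor\`eme 4.1.1, in the first case, and \cite{Ta2}, Theorem 2.5, in the second. Only finitely many $D$ occur, independently of $m$.

As $\nu$ varies, $\cN$ runs bijectively through a coset $\cN_0+J[n]$, where $J$ is the Jacobian of $Z_v$. Choose a complete intersection curve in $J$, of fixed class, which passes through $0$ and has no component in $n(\Theta_D-\cN_0)$. Its inverse image under multiplication by $n$ meets $\Theta_D-\cN_0$ properly. So the coset has $O(n^{2g_v-2})$ points on $\Theta_D$. There are $O(m)$ conditions and $n^{2g_v}$ characters.
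\end{proof}

We now turn to Artin--Schreier coverings. We give $H^1(\tX,\cO)$ the norm defined by the stable model. It is dual to the norm $\|\cdot\|$ on forms, and the Frobenius $F$ is adjoint to $C$. Fix a $\mu_n$-stable affine covering of this model, indexed by $a$.

\begin{lemma}\label{cech}
Let $c\in H^1(\tX,\cO)$ and $c'=Fc$ be represented by cocycles $h$, $h'$ with $|h|\le\|c\|$ and $|h'|\le\|c'\|$. There are functions $f_a$ and a global form $\omega$ such that
\[
h_{ab}^p-h'_{ab}=f_a-f_b,\qquad |f_a|\le\|c\|^p,\qquad |\omega-df_a|\le\|c'\|.
\]
We have $\|C\omega\|^p\le\|c'\|$ and $\|\omega\|\le\|c\|^p$. The last inequality is an equality if $\|c'\|<\|c\|^p$. If $c$ lies in an eigenspace of $\mu_n$, all these data may be taken in the corresponding eigenspaces.
\end{lemma}

\begin{proof}
The groups $H^1$ of the structure sheaf and of the dualizing sheaf of the stable model are torsion-free. The first fact gives the $f_a$. The cocycle $dh'$ has trivial class, so the second fact gives $dh'_{ab}=\theta_a-\theta_b$ with $|\theta_a|\le\|c'\|$. Put $\omega=df_a+\theta_a$. Then $C\omega=C\theta_a$, and the inequalities follow.

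If $\|c'\|<\|c\|^p$, rescaling and reducing gives $\bar h_{ab}^p=\bar f_a-\bar f_b$. If every $d\bar f_a$ vanished, the $\bar f_a$ would be $p$-th powers and $\bar h$ would be a coboundary, which it is not. For the last assertion, apply the projectors of $\mu_n$.
\end{proof}

\begin{lemma}\label{zero}
Let $D$ be a closed disc, and let $f_j$ be functions on a slightly larger closed disc. Suppose that, on the larger disc,
\[
|t_j|\to\infty,\qquad \|f_j\|^{1/p}=o(|t_j|),\qquad t_j^{-1}df_j\to w\neq0 .
\]
Suppose that the covering $z^p-z=f_j$ of the larger disc is an analytic domain in a proper hyperbolic curve. For large $j$, this curve has a vertex above $D$ if and only if $w$ has a zero in $D$.
\end{lemma}

\begin{proof}
Drop the constant term of $f_j$ and the terms of norm $<1$, and repeatedly replace $bT^{pi}$ by $b^{1/p}T^i$. This does not change the covering, and it changes $df_j$ by $o(|t_j|)$. So we may assume that $f=f_j$ has only terms of degree prime to $p$. For large $j$, its Weierstrass degree $r$ on $D$ is prime to $p$, and $r-1$ is the number of zeros of $w$ in $D$.

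If $r=1$, then $f$ is a coordinate on a slightly larger disc, and $z$ is a coordinate on its inverse image. So the inverse image $\widetilde D$ of $D$ lies in an open disc and contains no vertex.

Conversely, suppose that $\widetilde D$ contains no vertex. The reduction of $\widetilde D\to D$ is the radicial map $\bar z^p=\bar f$. Thus $\widetilde D$ is a connected affinoid in an open disc or annulus, with one boundary point and one place at infinity. It is therefore a closed disc. On it, $z$ has degree $r$, so $dz$ has $r-1$ zeros. But $dz=-df$ has $p(r-1)$ zeros. Hence $r=1$.
\end{proof}

\section{Artin--Schreier coverings of large conductor}

In this section we construct the coverings on which the paper rests. Let $X$ be good. Enlarge $K$ so that $G_K$ acts trivially on the oriented edges of $\cG$ and $X(K)\ne\emptyset$.

Fix a spanning tree of $\cG$ and two edges $e_1,e_2$ outside it. Let $e_1^*,e_2^*\in H^1(\cG,\Z)$ be the dual classes, and let $\gamma$ be the simple loop formed by $e_1$ and the tree. Let $X_{R,N}$ be the topological covering defined by $e_1^*\bmod R$ and $e_2^*\bmod N$. Here $R$ is prime to $p$ or is $\infty$, and $N$ is a power of $l$; unless $N=1$, we assume $N\ge4$. The graph of $X_{R,N}$ is a grid with $R$ \emph{columns} and $N$ \emph{rows} of copies of $\cG\setminus\{e_1,e_2\}$. Each row contains one component of the inverse image of $\gamma$, which we call its \emph{thread}. We also write $\gamma$ for translation by one column.

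Choose a weight $\rho$ on $X_{\infty,1}$ which has slope $1$ along the thread and satisfies $\rho\circ\gamma=\rho+\ell(\gamma)$. We pull it back to $X_{\infty,N}$.

Join the right halves of the threads in rows $0,1,-1$ by paths within these rows. The union contains a tree with one branch point and three legs, which eventually follow the three threads. Do the same with the left halves. For large $R$, place the first tree at column $0$ of $X_{R,N}$ and the second at column $\lfloor R/2\rfloor$. This gives two vertices $v_1,v_2$, joined by paths $P_1,P_2,P_3$ which are otherwise disjoint. Outside a bounded number of columns, these paths follow the threads in rows $0,1,-1$ respectively. We orient them from $v_1$ to $v_2$.

There is a weight $\rho_R$ on $X_{R,N}$ with the following properties.
\begin{itemize}
\item $0\le\rho_R\le\ell(P_1)$, and $\rho_R$ has slope $1$ along $P_1$.
\item Between $v_1$ and $v_2$, outside a bounded number of columns, $\rho_R-\rho$ is constant.
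\item All slopes of $\rho$ and $\rho_R$ are bounded by a constant $s_0$ independent of $R$ and $N$.
\end{itemize}
To obtain it, modify $\rho$ near $v_1$ and $v_2$, truncate, and interpolate over the remaining half of the columns.

Now fix $m$ so large that Lemma \ref{general} applies and $2s_0/n<1/(2p)$. Put
\[
a_1=\frac1n,\qquad a_2=\frac{p^m-p^{m-1}+1}{n},\qquad a_3=\frac{p^{m-1}-1}{n},\qquad \Lambda=\frac{\ell(P_1)}{n}.
\]
Then $a_1+a_2+a_3=1$, the distances from $a_2$ and $a_3$ to $\Z$ exceed $1/(2p)$, and $\Lambda$ grows linearly with $R$.

\begin{defi}
Choose characters as follows, with all local characters general.
\begin{enumerate}
\item[(i)] The character $\lambda$ of $X_{1,N}$ has exponents $a_1,a_2,a_3$ along the threads in rows $0,1,-1$, and exponent $0$ elsewhere. Let $\tX_\infty\to X_{\infty,N}$ be the pull-back of its covering.
\item[(ii)] The character $\lambda_R$ of $X_{R,N}$ has exponent $a_j$ along $P_j$, and exponent $0$ elsewhere. Its covering $\tX_R$ agrees with $\tX_\infty$ between $v_1$ and $v_2$, outside a bounded number of columns.
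\end{enumerate}
Translating by $\lfloor\sqrt R\rfloor$ columns gives maps $i_R$ from open subsets of $\tX_\infty$ to $\tX_R$. They are defined on any given compact subset for large $R$.
\end{defi}

\begin{lemma}\label{field}
There is a finite extension $K'\supseteq K(\mu_n)$, independent of $R$ and $N$, with the following property. The maximal abelian covering of exponent $n$ of $X_{R,N}$, its automorphisms over $X$, and its points above $X(K)$ are defined over $K'$, and its subcoverings have stable reduction over $K'$.
\end{lemma}

\begin{proof}
Choose a finite extension $K_1$ over which $X$ has stable reduction, and over which $\mu_n$ and the $n$-torsion of the Jacobians of the $Z_v$ are rational. Let $Q$ be the Galois group over $X$ of the covering in question. A point of $X(K)$ defines an action of $G_{K_1}$ on $Q$.

This action is trivial on $\Z/R\times\Z/N$. It is also trivial on the three graded pieces of the weight filtration of $H_1(X_{R,N},\Z/n)$. So it has exponent dividing $n^3$. Topological coverings split over rational points, so the fibres over $X(K)$ become rational over further extensions of exponent $n$. Stable reduction requires only the $n$-th root of a uniformizer. Finally, a local field has only finitely many Galois extensions of given exponent prime to $p$.
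\end{proof}

The situation is symmetric under exchanging $(\lambda_R,v_1,\rho_R)$ and $(\lambda_R^{-1},v_2,\ell(P_1)-\rho_R)$. All weights used below have slopes of absolute value at most $1/(2p)$ outside $P_1$. We call such a weight \emph{mild} if its slopes along $P_1$ have absolute value $<1/n$.

\begin{lemma}\label{table}
\begin{enumerate}
\item[(i)] If $i\not\equiv0,m\pmod{2m}$, then $B_v(\lambda_R^{p^i},0)=0$ for all $v$.
\item[(ii)] If $\psi$ is mild, then $B_v(\lambda_R,\psi)$ is a line for $v=v_1$ and is zero otherwise.
\item[(iii)] If $\psi$ has slope in $(1/n,2/n]$ along $P_1$, then $B_v(\lambda_R,\psi)=0$ for all $v$.
\item[(iv)] Suppose that $\psi$ has slope $1/n$ along $P_1$, and let $v\ne v_2$ lie on $P_1$. A nonzero element of $B_v(\lambda_R,\psi)$ has order exactly $1/n$ on the outgoing edge of $P_1$. If $v\ne v_1$, it has order exactly $-1/n$ on the incoming edge.
\end{enumerate}
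\end{lemma}

\begin{proof}
At unramified nodes, all these conditions just say that the form is holomorphic, since exact forms have no residues. So unramified vertices contribute nothing.

Let $r_i$ be the sum of the fractional parts of the $p^ia_j$. For $1\le i<m$ these are $p^i/n$, $p^{i-1}/n$ and $1-(p^i+p^{i-1})/n$. Hence $r_i=1$ for $0\le i<m$, and $r_i=2$ for $m\le i<2m$.

Let $k$ be the family of fractional parts of the exponents of $\lambda_R^{p^i}$ at $v$. The space in (i) or (ii) is the one attached to $k$, and $k'$ is the analogous family for $\lambda_R^{p^{i-1}}$. Thus $(|k'|,|k|)$ equals
\[
(r_{i-1},r_i)\ \text{ at }v_1,\qquad (3-r_{i-1},3-r_i)\ \text{ at }v_2,\qquad (1,1)\ \text{ at other ramified vertices}.
\]
This proves (i), and (ii) away from $v_1,v_2$. For $i=0$ the pair is $(2,1)$ at $v_1$ and $(1,2)$ at $v_2$.

In (iii), the entry $1/n$ on an outgoing edge of $P_1$ becomes $1+1/n$, and the entry $1-1/n$ on an incoming edge becomes $-1/n$. As $1/n$ is a $p$-adic unit, $k'$ does not change. The pairs become $(2,2)$ at $v_1$ and $(1,1)$ at the other vertices of $P_1$. This proves (iii).

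At $v_2$, the space in (ii) is contained in that in (iii). At $v_1$, it contains that in (iii) with codimension at most $1$, and it is nonzero because $\chi(\mathcal B)=1$. This completes (ii). An element violating (iv) would lie in one of the zero spaces in (ii) or (iii).
\end{proof}

\begin{prop}\label{singular}
The operator $C$ is bijective on $\lambda_R^{p^i}$-forms for all $i$. If $i\not\equiv0,m$, then $\|C\omega\|^p=\|\omega\|$. If $i\equiv0$ or $m$, the minimum of $\|C\omega\|^p/\|\omega\|$ is $\exp(-\Lambda)$.
\end{prop}

\begin{proof}
The source and target have the same dimension. The case $i\not\equiv0,m$ follows from Lemmas \ref{max} and \ref{table} (i). By symmetry it remains to treat $i=0$. Let $\varepsilon$ be the minimum, and let $\delta>0$ denote a small rational number.

For $\psi=(1+\delta)\rho_R/n$, Lemmas \ref{max} and \ref{table} (iii) give $\|C\omega\|^p_{\psi/p}=\|\omega\|_\psi$. Since $0\le\psi\le(1+\delta)\Lambda$, we obtain $\varepsilon\ge\exp(-\Lambda)$.

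For the opposite inequality, perturb $(1-\delta)(\rho_R/n-\Lambda)$ to a mild weight $\psi$ with no zero slope, such that $\psi\le0=\psi(v_2)$ and $\psi(v_1)$ is close to $-\Lambda$. For every oriented edge, let $k_e$ be the least element of $a(e)+\Z$ exceeding $s(e)$. Then $k_e\le1$ and $k_e+k_{\bar e}=1$.

Let $\Omega_v$ be the space of all $\lambda_{R,v}$-forms which are holomorphic on $Z_v^\circ$ and have orders $\ge k_e$. Since $\lambda_{R,v}\ne1$ and $k_e\le1$, Riemann--Roch gives $\dim\Omega_v=g_v-1+\sum_e(1-k_e)$. These numbers add up to the dimension of the space of $\lambda_R$-forms.

As in Lemma \ref{max}, the reduction of the unit ball of $\|\cdot\|_\psi$ embeds in $\bigoplus\Omega_v$. Working over a large finite extension of $K'$ and comparing dimensions, we see that it equals $\bigoplus\Omega_v$. The same holds for the target of $C$, with $\psi/p$ and $k'_e$. So the reduction of $C$ is a direct sum of local operators with kernels $B_v(\lambda_R,\psi)$. Their indices $\sum_e(k'_e-k_e)$ are $1$ at $v_1$, $-1$ at $v_2$, and $0$ elsewhere. By Lemma \ref{table} (ii), the kernel is a line at $v_1$ and the cokernel is a line at $v_2$. None of this changes if $\psi$ is replaced by $\delta\psi$.

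Choose $\beta$ in the target with $\|\beta\|_{\delta\psi/p}=1$, whose reduction is supported at $v_2$ and spans the cokernel. Since $\psi\le\delta\psi$, with equality at $v_2$, the same statements hold for $\|\cdot\|_{\psi/p}$. The map $(\omega,b)\mapsto C\omega-b^{1/p}\beta$ is then surjective on reductions. So its kernel contains a pair with $\|\omega\|_\psi=1$ and $|b|<1$, in which $\omega$ reduces to the kernel at $v_1$. Therefore
\[
\|\omega\|\ge\exp(-\psi(v_1)),\qquad \|C\omega\|^p\le\|\beta\|^p\le\exp(-\delta\min\psi).
\]
Letting $\delta\to0$ gives $\varepsilon\le\exp(-\Lambda)$.
\end{proof}

By the theory of elementary divisors, there is a $\lambda_R$-form $\omega_R$ defined over $K'$ with $\|\omega_R\|=1$ and $\|C\omega_R\|^p=\exp(-\Lambda)$.

\begin{prop}\label{wave}
After passing to a subsequence of any given sequence $R\to\infty$, there are $u_R\in K'$ with $\log|u_R|=O(\sqrt R)$ such that $u_R^{-1}i_R^*\omega_R$ converges on compact subsets to a nonzero exact $\lambda$-form $\eta$ on $\tX_\infty$. This form is defined over $K'$, and
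\[
\gamma^*\eta=\mu\eta,\qquad \mu\in K',\qquad |\mu|=\exp(-\ell(\gamma)/n).
\]
\end{prop}

\begin{proof}
Put $\psi=\min(\rho_R/n,\Lambda/2)$. The weight $\psi_1=(1-\delta)\psi$ is mild, and $\|C\omega_R\|^p_{\psi_1/p}<1\le\|\omega_R\|_{\psi_1}$. By Lemmas \ref{max} and \ref{table} (ii), the maximum defining $\|\omega_R\|_{\psi_1}$ is attained at $v_1$, where $\psi_1=0$. Letting $\delta\to0$ gives $\|\omega_R\|_\psi=1=|\omega_R|(v_1)$.

By Lemma \ref{table} (iv), the coefficient of $T^{1/n}$ on the first edge of $P_1$ has absolute value $1$. So the maximum is also attained at the next vertex of $P_1$, and we can continue. Hence, in the range $\rho_R/n\le\Lambda/2$,
\[
|\omega_R|\le\exp(-\rho_R/n),\quad\text{with equality on }P_1 .
\]
Choose $u_R$ so that $u_R^{-1}i_R^*\omega_R$ has absolute value $1$ at a fixed vertex of the thread in row $0$. These forms are bounded on compact subsets, and $K'$ is locally compact, so a subsequence converges. The limit $\eta$ is exact, and $|\eta|\exp(\rho/n)$ is bounded, and is a nonzero constant on this thread.

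Let $\eta_1\ne0$ be any exact $\lambda$-form on $\tX_\infty$, defined over a finite extension of $K'$, with $|\eta_1|\exp(\rho/n)$ bounded. The supremum is attained, because the values lie in a discrete group. The local statements of Lemma \ref{table} apply to $\lambda$. So the supremum is attained on the thread in row $0$, and by (iv) it is attained all along this thread. Moreover, the coefficient of $T^{1/n}$ on a fixed edge of the thread is nonzero. Consequently any two such forms are proportional. Apply this to $\eta$ and $\gamma^*\eta$.
\end{proof}

We identify $H^1(\tX_R,\F_p)$ with the fixed points of $F$ in $H^1(\tX_R,\cO)$. Let $H_R$ be the subgroup of classes of the form $\chi=\sum_{i\in\Z/2m}c_i$, with $c_i$ in the $\lambda_R^{p^i}$-eigenspace. Thus $Fc_i=c_{i+1}$.

\begin{prop}\label{classes}
There are proper subgroups $H_R^\circ\subsetneq H_R$ with the following property. Given $\chi_R\in H_R\setminus H_R^\circ$, there are scalars $t_R$ with $|t_R|\to\infty$ such that, on each disc in $\tX_\infty$, the class $i_R^*\chi_R$ has an equation $z^p-z=f_R$ with
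\[
t_R^{-1}df_R\to\eta,\qquad \|f_R\|^{1/p}=o(|t_R|).
\]
\end{prop}

\begin{proof}
By duality, Proposition \ref{singular} holds for $F$. So $F$ is bijective on the sum of these eigenspaces. It satisfies $\|Fc\|=\|c\|^p$, except on the eigenspaces of index $-1$ and $m-1$. There the minimum of $\|Fc\|/\|c\|^p$ is $\exp(-\Lambda)$.

Put $H_R^\circ=\{\chi:\|c_{-1}\|^p<\exp\Lambda\}$. To see that it is proper, note that an $\F_p$-basis of $H_R$ is a basis of the sum of the eigenspaces. Let $\|\cdot\|_*$ be the norm for which it is orthonormal. Then $\|Fc\|_*=\|c\|_*^p$, and iterating $F$ shows that $\|c\|_*\le\|c\|$. Let $M$ be the maximum of $\|c_{-1}\|$ on $H_R$. On the eigenspace of index $-1$ we have $\|c\|\le M\|c\|_*$, so
\[
\|Fc\|\ge\|Fc\|_*=\|c\|_*^p\ge M^{-p}\|c\|^p .
\]
Hence $M^p\ge\exp\Lambda$, as required.

Now let $\chi\notin H_R^\circ$. Then $x=\log\|\chi\|$ is positive, and $\|\chi\|$ is equal to $\|c_{-1}\|$ or $\|c_{m-1}\|$. We have $\|c_0\|^{p^{m-1}}=\|c_{m-1}\|$ and $\|c_0\|\ge\exp(-\Lambda)\|c_{-1}\|^p$, and likewise with the indices shifted by $m$. Hence $px\le\Lambda+p^{1-m}x$. Since $m\ge3$,
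\[
x\le\tfrac47\Lambda,\qquad px\le\tfrac87\Lambda .
\]
Apply Lemma \ref{cech} to each pair $(c_{i-1},c_i)$, and add the results. We obtain local equations $z^p-z=f_a$ for $\chi$, and $\lambda_R^{p^i}$-forms $\theta_i$, such that
\[
|f_a|\le\|\chi\|^p,\qquad \Bigl|df_a-\sum\theta_i\Bigr|\le\|\chi\|,\qquad \|C\theta_i\|^p\le\|\chi\| .
\]
We estimate the $\theta_i$ in turn.

For $i\not\equiv0,m$, we have $\|\theta_i\|\le\|c_{i-1}\|^p=\|c_i\|\le\exp(4\Lambda/7)$.

For $i=m$, apply the mirror image of Lemma \ref{table} (ii) to $\psi=(1-\delta)(\Lambda-\rho_R/n)$. It gives
\[
\|\theta_m\|_\psi\le\max\bigl(|\theta_m|(v_2),\|C\theta_m\|^p_{\psi/p}\bigr)\le\exp(11\Lambda/7).
\]
Therefore $|\theta_m|\le\exp(4\Lambda/7+\rho_R/n)$.

For $i=0$, we have $\exp\Lambda\le\|\theta_0\|=\|c_{-1}\|^p\le\exp(8\Lambda/7)$. Choose $b$ so that $\theta_0-b\omega_R$ has no term in $T^{1/n}$ on the first edge of $P_1$. Then $|b|\le\|\theta_0\|$. By Lemmas \ref{max} and \ref{table} (ii), (iv),
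\[
\|\theta_0-b\omega_R\|=\|C(\theta_0-b\omega_R)\|^p\le\exp(4\Lambda/7).
\]
In particular $|b|\ge\exp\Lambda$.

On the image under $i_R$ of a fixed compact set, $\rho_R=O(\sqrt R)$. So there $|df_a-b\omega_R|\le\exp(4\Lambda/7+O(\sqrt R))$. Each disc lies in one chart, and $t_R=bu_R$ has the required properties.
\end{proof}

\section{The proof of Theorem B}

We keep the notation of Section 2. Let $X^{(N)}$ be the Galois closure over $X$ of the covering defined by $\lambda$, and let $G$ be its group. There is an exact sequence
\[
1\to A\to G\to\Z/N\to1 .
\]
The conjugates $\lambda_h$ $(h\in\Z/N)$ of $\lambda$ embed $A$ in $\mu_n^{\Z/N}$. They are distinct, since $\lambda_h$ is ramified exactly in three consecutive rows.

The group $G\times\gamma^{\Z}$ acts on $X^{(N)}\times_XX_{\infty,1}$. We pull $\eta$ back to this space, and choose translates $\eta_h$ of it under $G$ on which $A$ acts by $\lambda_h$. They all have the \emph{same} multiplier $\mu$. So they are sections on $X^{(N)}$ of $\Omega^1\otimes\mathcal M$, where $\mathcal M$ is the line bundle on $X$ defined by $\mu$. Put
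\[
\F=\F_p(\mu_n),\qquad E=\F((\mu))\subseteq K',\qquad W=\bigoplus_{h}E\eta_h .
\]
Then $W$ is an absolutely irreducible representation of $G$ of dimension $N$ over $E$. Since $K'$ and $|\mu|$ do not depend on $N$, \emph{the degree $[K':E]$ does not depend on $N$.}

The finite sums $w=\sum_j g_j^*\eta$, with $g_j\in G\times\gamma^{\Z}$, make up the dense subgroup $\bigoplus\F[\mu^{\pm1}]\eta_h$ of $W$. Let $w\ne0$ be such a sum, let $D$ be a disc in $X^{(N)}$, and lift $D$ to $X^{(N)}\times_XX_{\infty,1}$. The maps $i_R\circ g_j$ lift $D$ to a disc $D_R$ in a connected component of
\[
X^{(N)}\times_X\tX_R\times_X\cdots\times_X\tX_R .
\]
On this component, the sum of the pull-backs of $\chi_R$ from the factors defines a $\Z/p$-covering. Proposition \ref{classes} and Lemma \ref{zero} give the following.

\begin{prop}\label{detect}
For large $R$ in the chosen subsequence, this $\Z/p$-covering has a vertex above $D_R$ if and only if $w$ has a zero in $D$.
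\end{prop}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{good}, we may assume that $X$ is good. Let $x\in X(\oK)$, and enlarge $K$ so that $x\in X(K)$. Take $N>[K':E]$, and let $\tilde x\in X^{(N)}(K')$ lie above $x$. Evaluation at $\tilde x$ is an $E$-linear map from $W$ to a line over $K'$. So some $w\ne0$ vanishes at $\tilde x$.

Given a disc $D\ni\tilde x$, every element of $W$ close to $w$ has a zero in $D$. By Proposition \ref{detect}, some covering has a vertex above $D$. Thus every disc in $X$ contains the image of a vertex.

Let $\xi$ be a type $2$ point. Choose three distinct open residue discs at $\xi$ which avoid the skeleton, and a Galois covering with a vertex above each of them. At any point above $\xi$, three distinct branches lead to vertices, by disjoint paths. This cannot happen inside an open disc or an open annulus. So this point is a vertex.
\end{proof}

\section{Reconstruction of points}

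Let $X/K$ and $Y/L$ be proper hyperbolic curves with $X$ non-isotrivial, and let $\alpha:\Pi_X\isom\Pi_Y$ be an isomorphism. In this section we transport the preceding constructions by $\alpha$.

The absolute Galois group of a local field of characteristic $p$ has no nontrivial topologically finitely generated closed normal subgroup (\cite{MiT}). So $\alpha(\Delta_X)=\Delta_Y$. The induced isomorphism $G_K\isom G_L$ preserves wild inertia, which is the largest normal pro-$p$ subgroup. It preserves inertia, which modulo wild inertia is the largest abelian normal subgroup. For a covering $X'$ of $X$, we write $Y'$ for the corresponding covering of $Y$.

\begin{prop}\label{transport}
\begin{enumerate}
\item[(i)] There are equivariant isomorphisms $\cG(X')\isom\cG(Y')$. They preserve the relation that one vertex lies above another. In particular, $Y$ is non-isotrivial.
\item[(ii)] For each $X'$, $\alpha$ induces isomorphisms of schemes between the corresponding curves $Z_v^\circ$. They lie over a single isomorphism $\sigma_0$ of the algebraically closed residue fields.
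\item[(iii)] There are equivariant bijections between the type $2$ points of $X'$ and of $Y'$, compatible with coverings. They preserve the property of being separated by a given finite set of type $2$ points. They induce inclusion-preserving bijections $D\mapsto D'$ between the discs in $X'$ and in $Y'$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The maximal prime-to-$p$ quotient of $\Delta_{X'}$ is the fundamental group of a graph of groups on $\cG(X')$. The vertex group $\Pi_v$ is the prime-to-$p$ fundamental group of $Z_v^\circ$, and it is also the decomposition group of $v$. By \cite{Mo3}, Corollary 2.7, an isomorphism between two such groups which is compatible with the outer actions of open subgroups of inertia arises from a unique isomorphism of graphs of groups. This gives the equivariant isomorphisms.

In the prime-to-$p$ quotient, a type $2$ point which is not a vertex has procyclic decomposition group, and distinct vertex groups have procyclic intersection. So a vertex $v''$ of a further covering lies above $v$ if and only if the image of its decomposition group is open in a conjugate of $\Pi_v$. Finally, $Y$ has a covering with singular stable reduction, so it is non-isotrivial.

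(ii) The group $\Pi_v$ is its own normalizer. So an open subgroup of $G_K$ acts on it by outer automorphisms, and this is the natural action through the residue field. Thus $\alpha$ induces an isomorphism between the geometrically prime-to-$p$ fundamental groups of models of corresponding curves $Z_v^\circ$ over finite fields. By \cite{ST}, Theorem 1, every such isomorphism comes from an isomorphism of schemes. Its effect on the constants is determined by its effect on a cuspidal inertia group. Adjacent vertices share such a group, so $\sigma_0$ does not depend on $v$.

(iii) The bijections exist by (i) and Theorem B. Given finitely many type $2$ points, pass to a Galois covering in which all points above them are vertices. Separation can then be read off from the graph. A type $2$ point is the boundary of a disc if and only if some other type $2$ point, itself not a vertex, separates it from all vertices. The other type $2$ points of the disc are those which its boundary separates from the vertices.
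\end{proof}

Suppose now that $X$ is good. Then so is $Y$. We carry out Sections 2 and 3 for both curves at once, with $m$ large enough for both. On $Y$ we use the corresponding subgraphs, and the characters obtained from $\lambda$ and $\lambda_R$ by $\alpha$ and $\sigma_0$. By (ii), they have the same exponents and are again general. We obtain $\eta'$, $\mu'$ and $W'$.

Let $\sigma:E\to\oL$ be the continuous embedding which is $\sigma_0$ on $\F$ and sends $\mu$ to $\mu'$. Then $\eta_h\mapsto\eta'_h$ defines a $\sigma$-semilinear and $G$-equivariant bijection $w\mapsto w'$ from $W$ to $W'$.

\begin{prop}\label{points}
There are continuous injections $\phi:X'(\oK)\to Y'(\oL)$, compatible with coverings, which map each disc $D$ into $D'$. If $w\in W$ vanishes at $x\in X^{(N)}(\oK)$, then $w'$ vanishes at $\phi(x)$.
\end{prop}

\begin{proof}
The isomorphism $\alpha$ identifies the groups $H_R$ for $X$ and $Y$. A group is not the union of two proper subgroups, so we may choose $\chi_R$ outside $H_R^\circ$ for both curves.

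On a connected open set bounded by vertices, the map $i_R\circ g_j$ is given by a connected component, of degree one, of a fibre product of finite coverings. So it is transported by Proposition \ref{transport} (iii), and we use the transported maps for $Y$. The discs $D_R$ and the $\Z/p$-coverings in Proposition \ref{detect} then correspond under $\alpha$. Consequently, for $w\ne0$,
\[
w\text{ has a zero in }D\iff w'\text{ has a zero in }D'.
\]
This holds first for the dense subgroup of $W$, and then for all $w\ne0$ by continuity.

Let $x$ be a zero of $w\ne0$, and let $D_j$ be discs shrinking to $x$. Since $w'$ has finitely many zeros, one of them lies in every $D'_j$. The $D'_j$ shrink to this point: otherwise they would all contain a fixed disc, and so would the $D_j$. Define $\phi(x)$ to be this point.

The property that corresponding discs shrink to corresponding points descends along coverings. By the proof of Theorem B, every point of a good curve is the image of a zero of some $w\neq 0$. As good coverings are cofinal, $\phi$ is defined on all coverings. Continuity and injectivity follow from the correspondence of discs.
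\end{proof}

\section{The proofs of Theorems A and C}

It remains to show that $\phi$ is algebraic. We need two algebraic lemmas. The first is a form of Artin's theorem on the algebraic independence of embeddings.

\begin{lemma}\label{artin}
Let $\tau_1,\tau_2$ be embeddings of a local field $K$ into an algebraically closed field. If a nonzero polynomial vanishes at $(\tau_1b,\tau_2b)$ for all $b$ in a nonempty open subset of $K$, then $\tau_2=\tau_1^{p^j}$ for some $j\in\Z$.
\end{lemma}

\begin{proof}
After an affine substitution, the open set is $\cO_K$. The Zariski closure of its image is a one-dimensional subgroup of $\mathbb G_a^2$, stable under multiplication by all $(\tau_1b,\tau_2b)$. Its identity component has an irreducible equation $P_1(x)=P_2(y)$, with $P_1,P_2$ nonzero additive polynomials. Taking $b$ to be a uniformizer shows that $P_1$ and $P_2$ are monomials. Taking $b$ arbitrary gives the result.
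\end{proof}

\begin{lemma}\label{secant}
Let $k$ be an algebraically closed field, and let $V$ be an irreducible representation over $k$, of dimension $N$, of a finite group $G$. Let $F_1,\dots,F_d$ be function fields of curves over $k$ with $G$-actions, algebraically independent inside an algebraically closed field. Let $\cU_i\subseteq V\otimes F_i$ be $G$-stable subspaces of dimension at most $r$, where $N>4dr^2$.

Suppose that a nonzero vector $u$ in the span of the $\cU_i$ has coordinates in an algebraically closed subfield $k_0$ of transcendence degree at most $1$ over $k$. Then, for some $i$, $F_i\subseteq k_0$ and $u$ lies in the span of $\cU_i$.
\end{lemma}

\begin{proof}
We first claim that $G$-stable subspaces $\cU_i'\subseteq V\otimes F_i$ of dimension at most $2r$ are linearly independent.

Fix $i$, and let $k_1$ be the algebraic closure of the compositum of the other $F_j$. For a subspace $S\subseteq V\otimes k_1$, let $\delta(S)$ be the dimension of $S\cap\cU'_i$ over $k_1F_i$. This function is $G$-invariant, and $\delta(S+S')\ge\delta(S)+\delta(S')-\delta(S\cap S')$.

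If the claim fails, there is a subspace $S_0$ of dimension at most $2dr$ with $\delta(S_0)>0$. Take one of least dimension. If $gS_0\not\subseteq S$, then $\delta(S\cap gS_0)=0$, and so $\delta(S+gS_0)>\delta(S)$. The translates of $S_0$ span $V\otimes k_1$, so at most $2r$ of them do. Hence $N\le4dr^2$, a contradiction. This proves the claim.

Write $u=\sum u_i$ with $u_i$ in the span of $\cU_i$, and discard the indices with $u_i=0$. Shrink $\cU_i$ to the smallest $G$-stable subspace whose span contains $u_i$. By irreducibility it is not defined over $k$. Replacing $F_i$ by a suitable $F_i^{p^j}$, we may assume that $\cU_i$ is not defined over $F_i^p$.

Let $x_i$ be a separating variable of $F_i$. Then $\partial_i=d/dx_i$ induces a nonzero linear map $\vartheta_i:\cU_i\to(V\otimes F_i)/\cU_i$. Its kernel is $G$-stable, so $\vartheta_i(u_i)\ne0$. The spaces $\cU_i'=\cU_i+\partial_i\cU_i$ are $G$-stable, hence independent by the claim.

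Let $F$ be the compositum of $k_0$ and the remaining $F_i$. The $u_i$ have coordinates in $F$, because the decomposition of $u$ is unique. If $F\ne k_0$, there is a nonzero $k_0$-derivation $\partial$ of $F$, and $\partial x_i\ne0$ for some $i$. Now $\sum_j\partial u_j=0$, and $\partial u_j$ lies in the span of $\cU'_j$. So $\partial u_i=0$. But $\partial u_i\equiv(\partial x_i)\vartheta_i(u_i)$ modulo $\cU_i$, a contradiction. Thus $F=k_0$, and by algebraic independence only one index remains.
\end{proof}

Let $X$ be good, with $K$ enlarged as in Section 2.

\begin{defi}
A \emph{branch} is a pair $(\tau,Z)$ of the following kind. First, $\tau:K\to\oL$ is a continuous embedding, with $\oL$ algebraic over its image. Second, $Z$ is an irreducible curve in $X^\tau\times Y_{\oL}$ dominating both factors, where $X^\tau=X\otimes_{K,\tau}\oL$. The \emph{support} of the branch is the closed set
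\[
\{x\in X(K):(\tau x,\phi x)\in Z\}.
\]
The branch is \emph{essential} if its support has nonempty interior. We write $\pr_1,\pr_2$ for the projections from the normalization of $Z$.
\end{defi}

Applying the relative Frobenius of $X^\tau$ gives a branch for $\tau^p$ with the same support. Two branches whose supports share a nonempty open set differ by a power of this operation. Indeed, $\tau_1x$ and $\tau_2x$ are then algebraically related, so Lemma \ref{artin} applies to an \'etale coordinate of $x$. After twisting, the two curves have infinitely many common points.

\begin{prop}\label{branch}
The supports of finitely many essential branches cover $X(K)$. For every essential branch and every $\xi\in H^1(\cG,\Z_l)$, we have $\pr_1^*\xi=\pr_2^*\alpha(\xi)$.
\end{prop}

\begin{proof}
\emph{Step 1: algebraicity.} Take $N>4[K':E]^5$, and let $V=W^\vee\otimes_{E,\sigma}\oL$. Trivialize $\Omega^1\otimes\mathcal M$ by a rational section on $X$ over $K'$. Evaluation then defines a $G$-invariant vector $\mathbf v\in W^\vee\otimes_EF$, where $F=K'(X^{(N)})$. In the same way, $w\mapsto w'(y)$ defines a $G$-equivariant rational function $\mathbf v'(y)$ on $Y^{(N)}$ with values in $V$.

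Let $q$ be the inseparable degree of $K'/E$. Then $K'^q$ is the maximal separable subextension, and $[F:F^q]=q^2$. Expand $\mathbf v=\sum b_j\mathbf v_j$ in a basis $(b_j)$ of $F/F^q$, with $\mathbf v_j\in W^\vee\otimes_EF^q$. The span $\cU$ of the $\mathbf v_j$ is the smallest subspace defined over $F^q$ which contains $\mathbf v$. So it is $G$-stable, of dimension at most $r=q^2$.

Let $\tau$ run over the embeddings $K'\to\oL$ extending $\sigma$. For almost all $x\in X^{(N)}(K')$, the vectors $\mathbf v_j(x)$ have coordinates in the separable extension $K'^q$. Hence the span of all the $\tau\mathbf v_j(x)$ is defined over $E$. Any $w\in W$ which annihilates this span vanishes at $x$. By Proposition \ref{points}, $w'$ then vanishes at $\phi x$. Therefore
\begin{equation}\label{span}
\mathbf v'(\phi x)\in\sum_\tau\cU^\tau_{\tau x}.
\end{equation}

For $x$ in any nonempty open set, the tuples $(\tau x)_\tau$ are Zariski dense in $\prod_\tau X^{(N),\tau}$. To see this, take an \'etale coordinate and raise it to the $q$-th power. The assertion becomes the Zariski density of an open subset of the $E$-vector space $K'^q$.

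Consider the Zariski closure of the points $((\tau x)_\tau,\phi x)$ in $\prod_\tau X^{(N),\tau}\times Y^{(N)}$. The components which do not dominate the first product account for a nowhere dense set of $x$. On any other component, (\ref{span}) holds at the generic point, and $y$ is not constant since $\phi$ is injective. By Lemma \ref{secant}, such a component maps into a curve $Z_N\subseteq X^{(N),\tau}\times Y^{(N)}$, for some $\tau$, which dominates both factors. At the generic point $(x,y)$ of $Z_N$,
\begin{equation}\label{line}
\mathbf v'(y)\in\cU^\tau_x .
\end{equation}
Since $\phi$ is continuous, the supports of these finitely many pairs $(\tau,Z_N)$ cover $X^{(N)}(K')$. By Lemma \ref{field}, their images in $X^\tau\times Y$ are branches whose supports cover $X(K)$. The essential ones among them still cover $X(K)$, since the union of their supports is closed and dense.

\emph{Step 2: the graph classes.} Fix an essential branch $(\tau,Z)$, and let $d_Z$ be the separable degree of $\pr_1$. For every large $N$, the branch is, up to Frobenius twist, the image of one of the curves $Z_N$. Let $P\subseteq G\times G$ be the stabilizer of $Z_N$. It is the image of the fundamental group of the normalization of $Z$, and its first projection has index at most $d_Z$ in $G$. We claim that, for large $N$, the two coordinates of each element of $P$ have the same image in $\Z/N$.

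Put $P_A=P\cap(A\times A)$. Its first projection has index at most $d_ZN$ in $A$. Let $A_0$ be the group of all $b_1^{-1}b_2$ with $(b_1,b_2)\in P_A$. By (\ref{line}) and equivariance, $A_0\cdot\mathbf v'(y)\subseteq\cU^\tau_x$. All the eigencomponents of $\mathbf v'(y)$ are nonzero. So the $\lambda_h$ have at most $r$ distinct restrictions to $A_0$, and $\#A_0\le n^r$.

Suppose that an element of $P$ has distinct images $h_1,h_2$ in $\Z/N$. It normalizes $P_A$. So for $(b_1,b_2)\in P_A$, we have
\[
({}^{h_1}b_1)^{-1}\cdot{}^{h_2}b_2\in A_0,\qquad {}^{h_2}(b_1^{-1}b_2)\in{}^{h_2}A_0,
\]
where the exponents denote conjugation. Hence the endomorphism $b\mapsto({}^{h_1}b)^{-1}\cdot{}^{h_2}b$ of $A$ has image of order at most $d_ZNn^{2r}$.

On the other hand, a generator of the inertia group of an edge in a thread has exactly three nontrivial coordinates in $\mu_n^{\Z/N}$, and they are consecutive. Its image under this endomorphism is nontrivial and has at most six nontrivial coordinates. At least $N/36$ translates of this image have disjoint supports. Thus $2^{N/36}\le d_ZNn^{2r}$. This is false for large $N$, since $d_Z$ and $n$ are fixed and $r$ is bounded.

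The claim says that $\pr_1^*e_2^*\equiv\pr_2^*\alpha(e_2^*)$ modulo $N$, for all large powers $N$ of $l$. Any edge outside the spanning tree can serve as $e_2$, so the proposition follows.
\end{proof}

Write $X^{\mathrm{u}}$ for the perfection of the universal covering of $X$. It is a scheme over $\oK$, with quotient $X^{\pf}$ by $\Pi_X$.

\begin{lemma}\label{rigid}
Let $X$ be proper and non-isotrivial. Let $\beta$ be an automorphism of $X^{\mathrm u}$ which commutes with an open subgroup of $\Delta_X$ and preserves the valuation ring of $\oK$. Then $\beta$ is a power of Frobenius.
\end{lemma}

\begin{proof}
The automorphism acts on the Berkovich spaces of all sufficiently large coverings. It fixes their vertices, because distinct vertices have non-conjugate vertex groups. By Theorem B it fixes all type $2$ points, and hence all closed points. So $(\beta f)(x)=\beta(f(x))$ for every function $f$ and every closed point $x$.

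For nonconstant $f$, the functions $f$ and $\beta f$ are algebraically dependent. By Lemma \ref{artin}, applied to each finite extension of $K$, $\beta$ acts on $\oK$ as some $\mathrm{Fr}^j$. It follows that $\beta f=f^{p^j}$ for all $f$.
\end{proof}

\begin{thm}\label{proper}
Let $X$, $Y$ be proper, with $X$ non-isotrivial, and let $\alpha:\Pi_X\isom\Pi_Y$ be an isomorphism. There is an isomorphism $X^{\mathrm u}\isom Y^{\mathrm u}$ which is equivariant with respect to $\alpha$. It is unique up to a power of Frobenius.
\end{thm}

\begin{proof}
An automorphism of $K^{\pf}$ preserves its henselian valuation. So uniqueness follows from Lemma \ref{rigid}.

For existence, it suffices to find an isomorphism $\tilde f$ which preserves the valuation rings of the constants and is equivariant for some open subgroup of $\Delta_X$ normal in $\Pi_X$. Indeed, for $g\in\Pi_X$, the automorphism $\tilde f^{-1}\alpha(g)^{-1}\tilde fg$ then satisfies the hypotheses of Lemma \ref{rigid}. It preserves the absolute value of $\oK$, so it is the identity. We may therefore assume that $X$ is good, and enlarge $K$. Fix an essential branch $(\tau,Z)$.

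Let $X_0$ be a Galois covering, with group $\Delta_0\subseteq\Delta_X$. Choose a disc $D$ in $X_0$ which is disjoint from its translates under $\Delta_X/\Delta_0$. By Theorem B, some good covering of $X_0$ has an edge above $D$. By Lemma \ref{good}, there is a good covering $X'$ of $X_0$, Galois over $X$ with group $Q$, whose graph has a cycle above $D$. Every element of $\Delta_X$ outside $\Delta_0$ moves this cycle to a disjoint one. So it acts nontrivially on $H^1(\cG(X'),\Z_l)$.

Choose a finite extension of $K$ over which $X'$, the action of $Q$, and all points above $X(K)$ are defined. Enlarge it as in Section 2, and apply Proposition \ref{branch} to $X'$. The images of the resulting essential branches have supports which cover $X(K)$. So, after a Frobenius twist, one of these branches $(\tau',Z')$ lies above $(\tau,Z)$.

Let $(g_1,g_2)\in Q\times Q$ stabilize $Z'$. For $\xi\in H^1(\cG(X'),\Z_l)$, Proposition \ref{branch} gives
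\[
\pr_1^*g_1^*\xi=\pr_2^*\alpha(g_2^*\xi)=\pr_1^*g_2^*\xi .
\]
Since $\pr_1^*$ is injective, $g_1\equiv g_2$ modulo $\Delta_0$. Extend $\tau'$ to an isomorphism $\bar\tau:\oK\isom\oL$, and use it to identify $\pi_1(X^\tau)$ with $\Delta_X$. We have shown that $\alpha\circ\pr_{1*}$ and $\pr_{2*}$ are conjugate modulo $\alpha(\Delta_0)$.

The extensions $\bar\tau$ of $\tau$ form a compact set. So one of them works for every $\Delta_0$, and then $\alpha\circ\pr_{1*}$ and $\pr_{2*}$ are conjugate.

Consider the two maps to $Y_{\oL}$ from a normalized component of $Z\times_{X^\tau}Z$. They induce the same map on the Tate modules of Jacobians. So they differ by a translation of the Jacobian of $Y$ which preserves $Y$. Such a translation is trivial, since $Y$ has genus at least $2$. Thus $\pr_1$ is purely inseparable, and by symmetry so is $\pr_2$. Hence $Z$ defines an isomorphism of perfections which induces $\alpha|_{\Delta_X}$ up to conjugation. A suitable lift of it is the required $\tilde f$.
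\end{proof}

\begin{proof}[Proof of Theorem A]
As in Section 4, any $\alpha$ preserves the geometric fundamental groups. By \cite{Mo3}, Corollary 2.7 (i), corresponding tame coverings have the same number of cusps. So $X$ is proper if and only if $Y$ is, and the proper case follows from Theorem \ref{proper}.

In general, a covering is unramified at the cusps exactly when the number of cusps is multiplied by its degree. So $\alpha$ induces isomorphisms between the fundamental groups of the compactifications of corresponding coverings.

Let $X$ be affine. Consider the open normal subgroups of $\Pi_X$ whose coverings $X'$ are ramified at every cusp and have compactification of genus at least $2$. They are cofinal. These compactifications are non-isotrivial. Otherwise their automorphisms, their quotients and the branch loci would be defined over $\overline\F_p$, and so would $X$.

Theorem \ref{proper} gives an isomorphism between the perfected universal coverings of the compactifications of $X'$ and $Y'$. As in its proof, Lemma \ref{rigid} shows that this isomorphism is equivariant for all of $\Pi_X$. By uniqueness, these isomorphisms are compatible as $X'$ varies, after normalization by powers of Frobenius. They preserve the points above the cusps, which are the points with nontrivial stabilizer in the geometric Galois group of $X'/X$. Passing to the limit and dividing by $\Pi_X$ gives an isomorphism $X^{\pf}\isom Y^{\pf}$ which induces $\alpha$. Uniqueness up to Frobenius follows from that for the compactifications.
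\end{proof}

\begin{proof}[Proof of Theorem C]
The isomorphism $f$ maps the field of constants $K^{\pf}$ onto $L^{\pf}$. So it induces isomorphisms $(X\setminus S)^{\pf}\isom(Y\setminus f(S))^{\pf}$ and $X_r^{\pf}\isom Y_r^{\pf}$. They are compatible with the cusps, the projections and the symmetric groups. Passing to the perfection does not change \'etale fundamental groups.
\end{proof}

\end{document}
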